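\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\K}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Her}{\mathrm{Her}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Eis}{\mathrm{Eis}}
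\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\mathrm{diag}}

\title{\textsc{The Iwasawa--Greenberg main conjecture for cusp forms on definite unitary groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the two-variable Iwasawa--Greenberg main conjecture for tempered cusp forms on definite unitary groups of any rank, attached to an imaginary quadratic field in which an odd prime $p$ splits. The equality of ideals is integral. There is no hypothesis on the local component at $p$, on the residual representation, or on the ramification.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Brief overview and relationship with other work}

In this paper, we prove Greenberg's main conjecture \cite{Gr} over the $\Z_p^2$-extension of an imaginary quadratic field for tempered cusp forms on definite unitary groups of any rank $r$. The result is an equality of ideals in the Iwasawa algebra, so it includes the $\mu$-invariants.

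For forms unramified at $p$, the $p$-adic $L$-function in question was constructed by Eischen and Wan \cite{EW}, together with a Klingen Eisenstein family on $U(r+1,1)$, as a first step toward this conjecture. The case $r=1$ goes back to Rubin \cite{Ru}. For $r=2$, one divisibility was proved under further hypotheses by Wan \cite{Wa20} and by Castella, Liu and Wan \cite{CLW}. Combined with Euler systems, this has led to main conjectures for modular forms; see for instance \cite{CLW2}. For general $r$ we know of no earlier proof of either divisibility. The nearest results are Wan's lower bounds for Selmer ranks of ordinary forms \cite{Wa19} and the upper bound of Liu, Tian and Xiao in an anticyclotomic Rankin--Selberg setting \cite{LTX}.

There are two obstacles in higher rank. To obtain congruences, one must know that the Eisenstein family is coprime to its constant term, and the known proofs of this are special to small rank. The opposite divisibility is normally proved with an Euler system, and no suitable one is available.

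We remove the first obstacle by inducing to $U(r+k,k)$ with $k$ large. A Fourier--Jacobi coefficient of the Klingen series is a finite sum, over CM points, of a theta series times a Siegel Eisenstein series. For large $k$, Mumford's embedding by theta constants lets us choose the theta series so that exactly one term survives modulo $p$. The resulting congruences bound the Selmer group only up to a power of $p$ and some abelian factors. We remove these errors, and obtain the opposite divisibility, by patching twists of auxiliary prime conductor into extra variables. With enough variables, every factor of an algebraic $p$-adic $L$-function through a given point has a trivial zero. The ratio of the algebraic and analytic functions has none, so it is a unit.

Several tools are adapted from other work. The Eisenstein measures follow \cite{EW,EHLS}, and the Fourier--Jacobi factorization follows \cite{Ik,Hs}. The lattice construction descends from \cite{Wi,SU,BC}, with a determinant of relations as in \cite{DKSW}. Lemma \ref{witness} uses a form of Chai's Hilbert trick \cite{Chai}. Classes coming from congruences at auxiliary primes or trivial zeros appear in \cite{BD,DDP}, transverse local conditions in \cite{MR}, and ultraprimes in \cite{Sw}. Tame twists with generic Bockstein maps were recently used to remove big image hypotheses from Euler system arguments in \cite{Xu}, which credits a manuscript of OpenAI and work of Fan and Wan. Proposition \ref{aux} is of the same nature.

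\subsection{Structure of the paper}

Section \ref{background} collects background. In Section \ref{eisenstein}, we construct the $p$-adic $L$-functions and the Klingen Eisenstein series, with tame twists. In Section \ref{nonvanishing}, we show that the Klingen series is nonzero modulo $p$. Section \ref{congruences} deduces Eisenstein congruences. In Section \ref{patching}, we patch the tame twists and study the Selmer groups. The main theorem is proved in Section \ref{proof}.

\subsection{Conventions and more detailed statement of main theorem}

Let $\K\subset\mathbb C$ be an imaginary quadratic field, with quadratic character $\chi_\K$ and conjugation $c$. Let $p=v\bar v$ be an odd split prime, and fix an isomorphism $\mathbb C\simeq\mathbb C_p$ inducing $v$. Let $\OO$ be the ring of integers in a finite extension of $\Q_p$, which we enlarge when needed. We write $\varpi$ for a uniformizer and $\OO^\ur$ for the completed maximal unramified extension. A superscript $\ur$ on an Iwasawa algebra means that its coefficients are extended to $\OO^\ur$. Let $\Gamma$ be the Galois group of the $\Z_p^2$-extension of $\K$, let $\Lambda=\OO[[\Gamma]]$, and let $\Psi:G_\K\to\Lambda^\times$ be the tautological character.

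Frobenius elements $\Fr$ are geometric, and the cyclotomic character $\eps$ has Hodge--Tate weight $1$. An algebraic Hecke character and its Galois character are denoted by the same letter. The CM periods $\Omega_\infty$ and $\Omega_p$ are those of \cite[\S2.8]{Hs}.

Let $H$ be a definite unitary group in $r\geq1$ variables for $\K/\Q$, and let $\pi$ be a tempered automorphic representation of $H(\A)$. Let $\rho$ be its Galois representation (Section \ref{galois}), with Hodge--Tate weights $a_i+1-i$ at $v$, where $a_1\geq\dots\geq a_r\geq0$. Let $\chi$ be a Hecke character of $\K$ with $\chi_\infty(z)=z^\kappa$ and $\kappa>2r$. Put $h_i=\kappa+a_i+1-i$ and $|a|=\sum a_i$.

Let $\Sigma$ be a finite set of rational primes other than $p$ such that $\rho\chi$ is unramified outside $\Sigma p$. Let $T$ be any stable $\OO$-lattice in $(\rho\chi)^\vee(1)$. For a Galois module $M$, put
\[
\Sel^\Sigma(M)=\ker\bigl(H^1(G_{\K,\Sigma p},M)\to H^1(\K_v,M)\bigr).
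\]
Let $X^\Sigma$ be the Pontryagin dual of $\Sel^\Sigma(T\otimes\Lambda^\vee(\Psi^{-1}))$.

\begin{theorem}\label{main}
The $\Lambda$-module $X^\Sigma$ is torsion. The ideal $\mathrm{char}_\Lambda(X^\Sigma)\Lambda^\ur$ has a generator $\mathcal L^\Sigma$ such that
\begin{equation}\label{interp}
\xi(\mathcal L^\Sigma)=\Bigl(\frac{\Omega_p}{\Omega_\infty}\Bigr)^{r\kappa+2|a|}\ \prod_{i=1}^r\frac{(h_i-1)!}{(2\pi\sqrt{-1})^{h_i}}\cdot\frac{L^{\Sigma p}(0,\rho\chi\xi)}{\gamma_v(0,\rho\chi\xi)}
\end{equation}
for every finite order character $\xi$ of $\Gamma$ for which $\chi\xi|_{\Q_p^\times}$ is ramified. Here $\gamma_v$ is the $\gamma$-factor of the Weil--Deligne representation at $v$, for an additive character of conductor $\Z_p$.
\end{theorem}

\begin{corollary}\label{cor}
Let $\xi:\Gamma\to\OO^\times$ be any continuous character, and let $M=T(\xi^{-1})\otimes\Q_p/\Z_p$. Then $\xi(\mathcal L^\Sigma)\neq0$ if and only if $\Sel^\Sigma(M)$ and $H^0(\K_v,M)$ are finite. In that case
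\[
\ord_\varpi\,\xi(\mathcal L^\Sigma)=\mathrm{length}\,\Sel^\Sigma(M)+\mathrm{length}\,H^0(\K_v,M)-\mathrm{length}\,H^0(\K,M).
\]
\end{corollary}

\begin{remark}
The conditions on $a_r$ and $\chi_\infty$ are normalizations. Any twist of any $\rho$ by an algebraic Hecke character can be put in this form by twisting $\pi$ by a character of the determinant and changing $\rho\chi$ by a character of $\Gamma$. For $r=2$, the theorem gives the $\Sigma$-imprimitive form of the conjecture stated in the introduction of \cite{CLW}, for every newform that transfers to a definite unitary group.
\end{remark}

\section{Background}\label{background}

\subsection{Unitary Groups}

Write $H=\{h:h\delta h^*=\delta\}$, where $\delta$ is diagonal with purely imaginary entries in $\OO_\K$ that are prime to $p$ and lie in the upper half plane. For $k\geq0$ and $n=r+k$, let $G_n$ and $G'=G'_k$ be the unitary groups of
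\[
\begin{pmatrix}&1_n\\-1_n&\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}&&1_k\\&\delta&\\-1_k&&\end{pmatrix},
\qquad\text{and put}\quad\Upsilon=\begin{pmatrix}1&-\delta/2\\1&\delta/2\end{pmatrix}^{-1}.
\]
Divide the coordinates of $G_n$ into blocks of sizes $(k,r,k,r)$, and let $\Upsilon$ and $G_r$ act on the blocks of size $r$. Then $\iota(g,h)=\Upsilon\,\diag(g,h)\Upsilon^{-1}$ embeds $G'\times H$ in $G_n$. For $k=0$, the image is the stabilizer of the point $z_0=\delta/2$ of the Hermitian half space.

A split place $u\mid\ell$ identifies each of our groups over $\Q_\ell$ with a general linear group over $\K_u$. We write $\Upsilon_u\in G_r(\Q_\ell)$ for the element corresponding to $\Upsilon$. At $p$ we always use $u=v$. Put $\mathbb H=\{x\in H(\A_f):x_p\in\GL_r(\Z_p)\}$.

Let $V_a$ be the polynomial representation of $\GL_r$ of highest weight $(a_i)$. We realize $\pi$ in the continuous $p$-adic functions on $H(\Q)\backslash H(\A_f)$ by $\varphi(x)=\langle l,x_p^{-1}\varphi^{\rm alg}(x)\rangle$. Here $l\in V_a$, and $\varphi^{\rm alg}$ is a $V_a^\vee$-valued algebraic modular form belonging to $\pi$.

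\subsection{Galois Representations}\label{galois}

Let $\sigma$ be a cuspidal representation of a unitary group in $m$ variables for $\K/\Q$, cohomological at infinity. Extend it to the similitude group and combine the base change theorem of \cite{Shin} with \cite{CH,Ca}. This gives a semisimple de Rham representation $\rho_\sigma$ of $G_\K$ with the following properties.
\begin{itemize}
\item Its $m$ Hodge--Tate weights are distinct and determined by $\sigma_\infty$, and $\rho_\sigma^c\simeq\rho_\sigma^\vee\eps^{1-m}$.
\item At every split place $u$, including $v$, its Weil--Deligne representation is the parameter of $\sigma_u|\det|^{(1-m)/2}$, up to Frobenius semisimplification. It also matches $\sigma$ at the unramified inert places.
\item Each irreducible constituent is pure, of weight between $0$ and $2m-2$. If $\sigma$ is tempered, then $\rho_\sigma$ corresponds at all places to a sum of cuspidal representations of general linear groups with tempered local components.
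\end{itemize}

\subsection{Igusa Towers and Integral Forms}\label{igusa}

We use only scalar weights. Weight $\kappa$ on $G_n$ refers to the factor $\det(CZ+D)^\kappa$, and on $G'$ to the corresponding $k\times k$ determinant. Let $\mathsf N$ be the unipotent radical of the upper parabolic of type $(n,n)$ in $G_n(\Q_p)$, or of type $(k+r,k)$ in $G'(\Q_p)$. A holomorphic form fixed by $\mathsf N(\Z_p)$ defines a function on the Igusa tower over $\mathbb C_p$. We call the form \emph{integral} if this function is integral. If $R$ is a finite flat reduced $\OO^\ur$-algebra, an \emph{$R$-form} is an element of $\{\text{integral forms}\}\otimes R$.

Denote the diagonal blocks of $G'(\Q_p)$, of sizes $(k,r,k)$, by $(a,h,d)$. Let $K'_p\subset\GL_{r+2k}(\Z_p)$ consist of the matrices that, modulo a large power of $p$, are upper triangular for the order $(h,a,d)$ and satisfy $h=1$ and $\det a=\det d=1$. For a triple of scalars $\alpha=(a,h,d)$ with $\ord\,h\geq\ord\,a\geq\ord\,d$, put
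\[
U^\flat_\alpha F(g)=d^{-\kappa k}\int_{\mathsf N(\Z_p)}F(gx\alpha)\,dx,\qquad U_\alpha F(g)=\sum_y U^\flat_\alpha F(gy).
\]
Here $y$ runs over the unipotent matrices with an integral $(h,a)$-block, taken modulo $h/a$.

We use the following standard facts; see \cite[Chapter 8]{Hi}, \cite[\S\S2--3]{Hs} and \cite[\S\S2--3]{EHLS}.
\begin{itemize}
\item[(I1)] The $q$-expansion principle. On $G_n$, integrality and congruences can be tested on the Fourier coefficients at the cusps given by elements of the Siegel Levi subgroup over $\A_f$ that are integral at $p$.
\item[(I2)] For $x\in\mathbb H$, the pullback $E\mapsto(\Omega_p/\Omega_\infty)^{r\kappa}E(\iota(\,\cdot\,,x)\Upsilon_v)$ is, up to a unit, induced by a morphism of Igusa towers. So are the restrictions from $G'$ to $G_k\times\{x\}$ and from $G_r$ to $\SL_2^r$. All of them preserve integrality and congruences.
\item[(I3)] The prime-to-$p$ Hecke operators and the operators $U^\flat_\alpha$ and $U_\alpha$ come from integral operators on the Igusa tower that do not depend on $\kappa$. (In Serre--Tate coordinates, the average over $\mathsf N(\Z_p)$ discards the monomials with nonintegral exponents.)
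\end{itemize}
The diamond operators at $p$ are normalized so that they give the action of $\GL_k(\Z_p)^2$ on the tower.

\begin{lemma}\label{lift}
Let $K'=K'^pK'_p$ be neat, and let $\mathfrak a\subset R$ be an ideal containing a power of $p$. Let $F$ be an $R$-form on $G'$ of level $K'$ that vanishes modulo $\mathfrak a$ at the zero-dimensional cusps of the Igusa tower. Then $F$ is congruent modulo $\mathfrak a$ to an $R$-form of level $K'$, of arbitrarily large weight, that vanishes at all zero-dimensional cusps of the Shimura variety.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the normalization in level $K'$ of the integral minimal compactification of hyperspecial level \cite{Lan}. The line bundle of weight one is ample, and the ordinary locus is an affine formal scheme. The toroidal Igusa variety of level $K'$ is finite \'etale over the toroidal ordinary locus of hyperspecial level. Its Stein factorization $\mathcal Y$ is open and closed in the ordinary locus of $\mathcal S$.

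Above a zero-dimensional cusp of hyperspecial level, the toroidal boundary is proper and flat with reduced fibres, and so is any finite \'etale cover of it. The two fibres of such a cover have the same geometric connected components. Hence distinct zero-dimensional cusps of $\mathcal Y$ have distinct reductions. So the closure $\mathcal C\subset\mathcal S$ of all zero-dimensional cusps meets $\mathcal Y$ in a disjoint union of sections.

Since $\mathcal Y$ is affine, we can change $F|_{\mathcal Y}$ modulo $\mathfrak a$ so that it vanishes on $\mathcal C$. Extend it by zero to the rest of the ordinary locus and reduce it modulo a power of $p$ in $\mathfrak a$. After multiplication by a high power of a lifted Hasse invariant, it extends to a section on $\mathcal S$, modulo that power of $p$, of a twist of the ideal sheaf of $\mathcal C$. This section lifts by Serre's vanishing theorem.
\end{proof}

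\section{Eisenstein Series and Pullback Formulas}\label{eisenstein}

\subsection{Tame Twists}

Fix an $\OO$-valued $\varphi\in\pi$. After translating and scaling it, we may assume $\varphi(1)=1$. Fix a Hecke character $\mu$, unramified at $p$, with $\mu_\infty(z)=z$ and $\mu|_{\A^\times}=\chi_\K|\cdot|$.

Enlarging $\Sigma$ multiplies both the characteristic ideal and \eqref{interp} by the same Euler factors (Lemma \ref{square}), so we enlarge it freely. We assume that it contains $2$, the primes dividing $\det\delta$, and all primes other than $p$ at which $\K$, $\chi$ or $\mu$ ramifies or $\varphi$ is not spherical. Choose a neat group $K=\prod K_\ell$ with $K_\ell=H(\Z_\ell)$ for $\ell\notin\Sigma$. For $\ell\in\Sigma$, we take $K_\ell$ to be a pro-$\ell$ group small enough to fix all the data in use. Shrinking it changes our sums by $p$-adic units.

A \emph{tame datum} consists of an integer $t$, a finite set $Q$ of split places $w$ of $\K$, and characters $\eta_w:G_\K\to\Z/p^t$. The residue characteristics $q$ of the $w$ are distinct and lie outside $\Sigma p$. Each $\eta_w$ is unramified outside $w$ and totally ramified at $w$. Put
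\[
A=\OO[[\Gamma\times\Z_p^Q]]=\Lambda[[s_w:w\in Q]],\qquad A_t=\OO[[\Gamma\times(\Z/p^t)^Q]].
\]
Let $\m$ be the maximal ideal, and let $\Psi$ now denote the tautological character with values in $A_t$. Let $S$ consist of $\Sigma$, $p$ and the primes $q$.

For a finite order character $\xi$ of $A_t$, put
\[
\chi_\xi=\chi\xi,\qquad\psi=\chi_\xi|_{\A^\times},\qquad\nu_j=\psi\chi_\K^j|\cdot|^{-j}.
\]
We always assume that $\psi_p$ is ramified, of conductor $p^e$. For a place $u\nmid p$ at which $\Psi$ is unramified, put $P_u=\det(1-\Fr_u\mid(\rho\chi\Psi)^{I_u})$. Define $P_u^*$ in the same way from $(\rho\chi\Psi)^\vee(1)$. Let $P_\Sigma$ and $P^*_\Sigma$ be the products over the places above $\Sigma$.

\subsection{Siegel Eisenstein Series}

Assume $\kappa>2n$. A \emph{section} is a smooth function on $G_n(\A)$ with $f\bigl(\left(\begin{smallmatrix}a&*\\0&d\end{smallmatrix}\right)g\bigr)=\chi_\xi(\det d)^{-1}f(g)$. Its Eisenstein series $E(f)$ converges absolutely. Let $P'\subset G'$ be the upper parabolic subgroup. Since $H$ is anisotropic, the pullback formula \cite[\S22]{Sh97} for an automorphic form $\varphi'$ on $H$ reads
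\begin{equation}\label{pullback}
\begin{gathered}
\int_{H(\Q)\backslash H(\A)}E(f)(\iota(g,h))\chi_\xi(\det h)\varphi'(h)\,dh=\sum_{\gamma\in P'(\Q)\backslash G'(\Q)}F(\gamma g),\\
F(g)=\int_{H(\A)}f(\iota(g,h))\chi_\xi(\det h)\varphi'(h)\,dh .
\end{gathered}
\end{equation}

For a Schwartz function $\Phi$ on $\Her_n(\Q_\ell)$, let $f_\Phi$ be the section supported on the big cell with value $\Phi(X)$ at $\left(\begin{smallmatrix}0&-1\\1&X\end{smallmatrix}\right)$. Its Whittaker integral $W_\beta(f_\Phi)$ is the Fourier transform $\hat\Phi(\beta)$. A family of sections at $\ell\neq p$ is \emph{integral} if its values lie in $A_t^\ur$. It is \emph{interior} if it is supported on the open $G'\times H$-orbit of Lagrangians. This orbit consists of the Lagrangians that meet trivially the subspace on which $\iota(1,H)$ acts. For an interior section, $h\mapsto f(\iota(g,h))$ has compact support.

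We choose the local sections as follows.
\begin{itemize}
\item At $\infty$ we take the holomorphic section of weight $\kappa$, and outside $S$ the spherical section.
\item At $\ell\in\Sigma$ we take an integral section, specified later.
\item At $q$ we take the right translate by $\Upsilon_{\bar w}$ of $f_\Phi$, where $\Phi$ is the characteristic function of $\Her_n(\Z_q)$.
\item At $p$ we take the section supported on the cosets of $\left(\begin{smallmatrix}1&0\\C&1\end{smallmatrix}\right)$ with $C\equiv0\bmod p^e$, with value $1$ at these matrices.
\end{itemize}
Let $\mathbf e_p$ be the standard additive character, and put
\[
\zeta_j=\frac{(\kappa-j-1)!}{(-2\pi\sqrt{-1})^{\kappa-j}}\cdot\frac{L^S(0,\nu_j)}{\mathfrak g(\nu_j)},\qquad\mathfrak g(\nu)=\int_{p^{-e}\Z_p^\times}\nu_p(x)^{-1}\mathbf e_p(-x)\,dx,\qquad E_n=\zeta_0\cdots\zeta_{n-1}E(f).
\]
The numbers $\zeta_j$ are the values of a Kubota--Leopoldt element $\zeta_j\in A_t^\ur$. There is no pole, because an Euler factor away from $p$ is omitted: $\zeta_j$ is built from the measures with Amice transforms $(1-\omega Y)^{-1}$, where $\omega\neq1$ is a root of unity of order prime to $p$. For the same reason, if $Q\neq\emptyset$, then
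\begin{equation}\label{zetaeuler}
\zeta_j\text{ is divisible by }\ \mathcal E_j=\prod_{\ell\in\Sigma}L_\ell(0,\nu_j)^{-1}.
\end{equation}

For $\beta>0$ in $M_n(\Z_p)$, the Fourier coefficient of $E_n$ at the cusp $1$ is
\begin{equation}\label{fourier}
c_n\prod_{\ell\notin S}F_\ell(\beta,\psi_\ell(\ell))\prod_{\ell\in S\smallsetminus\{p\}}W_\beta(f_\ell)\cdot\psi_p(\det\beta)\,|\det\beta|_p^{-n}(\det\beta)^{\kappa-n}.
\end{equation}
It is zero if $\beta\notin M_n(\Z_p)$. Here $c_n$ is a unit depending only on $n$ and $\K$. The Siegel series $F_\ell$ is a polynomial over $\Z[1/\ell]$, equal to $1$ for unimodular $\beta$ and to $0$ for nonintegral $\beta$. See \cite[\S\S18--19]{Sh97}, and for the factor at $p$ see \cite[\S11.4]{SU} or \cite[\S4.3]{EW}. At the other cusps in (I1), one replaces $\beta$ by $a^*\beta a$ in the finite local factors and multiplies by a unit.

The integrals $W_\beta(f_\ell)$ are finite sums, so \eqref{fourier} lies in $A_t^\ur$. The Siegel operator takes $E(f)$ to the Eisenstein series of the restricted section. Hence a coefficient of rank $j$ is $\zeta_j\cdots\zeta_{n-1}$ times a nondegenerate coefficient of a series $E_j$. By (I1), $E_n$ is therefore a $p$-adic form with coefficients in $A_t^\ur$.

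For a locally constant function $\phi:M_n(\Z_p)\to\OO$, let $E_n[\phi]$ be obtained by multiplying the $\beta$-th coefficient by $\phi(\beta)$. This replaces $f_p$ by a combination of its translates under $\mathsf N(\Q_p)$. By (I1), the definition extends to continuous $\phi$. A change of variables in the Whittaker integrals, which determine the section, shows that translation by $\diag(a,d)\in\GL_n(\Q_p)^2$ acts by
\begin{equation}\label{levi}
\phi(\beta)\longmapsto\chi_{\xi,\bar v}(\det a)\,\chi_{\xi,v}(\det d)^{-1}\phi(d^{-1}\beta a).
\end{equation}
For $x\in\mathbb H$, we abbreviate
\[
E\langle g,x\rangle=(\Omega_p/\Omega_\infty)^{r\kappa}E(\iota(g,x)\Upsilon_v)\,\chi_\xi(\det x).
\]

\subsection{$p$-adic $L$-Functions}

Take $n=r$. At $\ell\in\Sigma$, use the interior section for which $f(\iota(1,h))$ is the characteristic function of $K_\ell$. For a continuous function $\varphi'$ on $H(\Q)\backslash H(\A_f)/K^p$, let $\varphi'_x(\beta)=\varphi'(x\beta)$ on $\GL_r(\Z_p)$, extended by zero. Define
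\[
\mathbf L\varphi'(y)=\sum_{x\in H(\Q)\backslash H(\A_f)/K}E_r[\varphi'_x]\langle y,x\rangle\qquad(x,y\in\mathbb H).
\]
The summands are well defined by \eqref{levi}. By (I2), $\mathbf L$ takes $\OO$-valued functions to $A_t^\ur$-valued functions.

\begin{proposition}\label{Lfunction}
There is an element $L_Q\in A_t^\ur$ whose values are given by \eqref{interp}, with the Euler factors at the places $w\in Q$ also omitted. The operator $\mathbf L$ acts on the vectors of $\pi$ by a fixed unit times $L_Q$.
\end{proposition}

\begin{proof}
First let $\varphi'$ be fixed by $K_p^m=1+p^mM_r(\Z_p)$, with $m\geq e$. Up to the normalizing constants, $\mathbf L\varphi'$ is the integral \eqref{pullback} for $\phi=1_{K_p^m}$, where $K^pK_p^m$ has volume $1$. Comparing $q$-expansions, we may replace the section at $p$ by $\prod_j\mathfrak g(\nu_j)\cdot f_\Phi$ with $\hat\Phi=1_{K_p^m}$.

The bottom rows of $\iota(1,h)\Upsilon$ are $\delta^{-1}(-1,h)$. So at a split place $u$, up to a value of $\chi_\xi$ that does not depend on $h$,
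\[
f_\Phi(\iota(1,h)\Upsilon_u)\,\chi_\xi(\det h)=\Phi(-h)\,\chi_{\xi,u}(\det h).
\]
The integrals at $q$ and $p$ are therefore those of Godement and Jacquet \cite{GJ}. At $q$ we get $L_{\bar w}(0,\rho\chi_\xi)$, and at $p$ the local functional equation gives $\gamma_v(0,\rho\chi_\xi)^{-1}$. The integral is the identity at $\Sigma$. At $\ell\notin S$ it is $L_\ell(0,\rho\chi_\xi)/\prod_{j<r}L_\ell(0,\nu_j)$. This proves the proposition when $a=0$.

In general, $\varphi'_x$ agrees on $K_p^m$ with the polynomial $P_x(\beta)=\langle\beta l,x_p^{-1}\varphi'^{\rm alg}(x)\rangle$. Multiplying Fourier coefficients by $P_x(\beta)$ is a $p$-adic differential operator, and at CM points it agrees with the Maass--Shimura operator up to periods \cite{Ei}. In the bounded coordinate $W=(Z-z_0)(Z+z_0)^{-1}$, its value is thus given, up to a fixed unit, by $(\Omega_p/\Omega_\infty)^{2|a|}(2\pi\sqrt{-1})^{-|a|}P_x(\partial_W)$ at $W=0$. The terms of the Eisenstein series are indexed by $\gamma\in H(\Q)$, and they depend on $W$ through $\det(1-\gamma^{-1}W)^{-\kappa}$. By \cite{FK},
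\[
P_x(\partial_W)\det(1-\gamma^{-1}W)^{-\kappa}\big|_{W=0}=\prod_{i=1}^r\frac{(h_i-1)!}{(\kappa-i)!}\cdot P_x(\gamma^{-1}).
\]
Since $\gamma\varphi'^{\rm alg}(x)=\varphi'^{\rm alg}(\gamma x)$, the sum unfolds as before and gives \eqref{interp}.
\end{proof}

\begin{remark}\label{kappa}
The coefficients \eqref{fourier} depend only on the $p$-adic character $\chi\Psi$. So replacing $\chi$ by its twist by a character of $\Gamma$ twists $L_\emptyset$ and $X^\Sigma$ in the same way. We may therefore increase $\kappa$ at will, without changing anything modulo $\m$.
\end{remark}

\begin{lemma}\label{euler}
There is an integer $c_0$, independent of the tame datum, such that $p^{c_0}P^*_\Sigma L_Q\in P_\Sigma A_t^\ur$.
\end{lemma}

\begin{proof}
At $\ell\in\Sigma$, let $f^*_\ell$ be the section defined by $K_\ell$ as above, but for the character $\chi_\xi^{-c}|\cdot|_\K^r$. Use instead of $f_\ell$ its image under the normalized intertwining operator of \cite{LR}. That operator preserves nondegenerate Whittaker integrals up to values of $\chi_\xi$, powers of $\ell$, and finitely many fixed constants. So the coefficients \eqref{fourier} lie in $p^{-c_0}A_t^\ur$, with $c_0$ depending only on the data at $\Sigma$. By the local functional equation, the integral at $\ell$ is now the doubling $\gamma$-factor, up to factors of the same kind.

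It remains to see that this $\gamma$-factor is $\prod_{u\mid\ell}P_u^*/P_u$ up to a monomial. This is known at split primes. For the others, compare the global functional equation of \cite[Theorem 4]{LR} with that of the base change of $\pi$. It shows that the product over $\ell\in\Sigma$ of the ratios of the two $\gamma$-factors has zeros and poles only in a horizontal strip. The ratio at $\ell$ is a rational function of $\ell^{-s}$, and the periods $2\pi\sqrt{-1}/\log\ell$ are pairwise incommensurable. Hence each ratio is a monomial.
\end{proof}

\subsection{Klingen Eisenstein Series}

Now let $k\geq1$, and let the sections at $\Sigma$ be integral and interior. Let $R$ be the image of $A_t^\ur$ under a finite set of characters $\xi$ that are ramified at every $w\in Q$. Since $((1+s_w)^{p^t}-1)/s_w\in\m^t$, we may choose this set so large that $R$ surjects onto $A^\ur/\m^t$.

Choose a locally constant $K^p$-invariant function $\varphi_0\equiv\varphi\bmod\varpi^t$. Write $\beta=\left(\begin{smallmatrix}b&u\\u'&B\end{smallmatrix}\right)$ in blocks of sizes $(k,r)$, and put
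\[
\Eis(g)=\sum_{x\in H(\Q)\backslash H(\A_f)/K}E_n[\varphi_{0,x}(B)]\langle g,x\rangle .
\]
By (I2) and \eqref{levi}, this is an $R$-form on $G'$ of some level $K'$ with $p$-part $K'_p$. We take $K'$ hyperspecial outside $S$. We take $K'_q$ to consist of the matrices that modulo $\bar w$ are upper triangular of type $(k+r,k)$ with $\det d=1$.

Let $\mathcal H$ be the algebra generated by the spherical Hecke operators at split primes outside $S$, the $U_\alpha$, and the diamond operators at $p$ and at the primes $q$. Put $\V_\Eis=\V_1\oplus\V_2\oplus\V_3$, where
\[
\V_1=\bigoplus_{i=0}^{k-1}\chi\Psi\eps^{-i},\qquad\V_2=\bigoplus_{i=0}^{k-1}(\chi\Psi)^{-c}\eps^{r+1+i},\qquad\V_3=\rho^\vee(1).
\]

\begin{proposition}\label{klingen}
The following hold modulo $\m^t$.
\begin{itemize}
\item[(i)] $\Eis$ is an eigenform for $\mathcal H$, with eigenvalues $\lambda:\mathcal H\to A_t$. Its Hecke polynomials are those of $\V_\Eis^\vee\eps^{1-k}$. The $U_\alpha$ and the diamond operators at $p$ act through the $p$-adic central character of $\varphi$ on $h$, and through the Galois characters $(\chi\Psi)_{\bar v}$ on $\det a$ and $(\chi\Psi)_v^{-1}$ on $\det d$. In particular, their eigenvalues are units. The diamond operators at $q$ act through $\Psi_w(\det d)$.
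\item[(ii)] The values of $\Eis$ at the zero-dimensional cusps of the Igusa tower are divisible by $L_Q\zeta_r\cdots\zeta_{n-1}$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) By \eqref{pullback}, $\Eis$ is induced from $\varphi_0$ and $\chi_\xi^{-1}\circ\det$. This gives the Hecke polynomials. The section at $q$ is an eigenvector for the parahoric subgroup, with the stated character.

At $p$ we use \eqref{levi}. Averaging over $\mathsf N(\Z_p)\subset G'(\Q_p)$ restricts $(b,u)$ to be integral, and our function does not depend on $(b,u)$. This deals with the block $d$, and the center acts by the central character. For $\alpha=(1,p^m,1)$, also translate the variable in $H$ by the central element $p^m$. Then \eqref{levi} shows that
\begin{equation}\label{flat}
U^\flat_\alpha\ \text{ replaces }\ \varphi_0(xB)\ \text{ by }\ \varphi_0(xBp^m)\cdot1_{p^mM_{r\times k}(\Z_p)}(u').
\end{equation}
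Translation by $y$ replaces $u'$ by $u'+By$. As $B$ is invertible, summing over $y$ removes the last factor.

(ii) The value at a cusp $g$ is the normalized integral $F(g)$ of \eqref{pullback}. We compare it with $\mathbf L$, place by place. The normalizing constants differ by $\zeta_r\cdots\zeta_{n-1}$. Left multiplication by $P'$ contributes only units and a change of the point of $H$ at which we evaluate. So outside $S$ we may take $g_\ell$ integral, and then the local integrals agree.

At $\Sigma$, the local integral is an $R$-linear combination of translations, because the section is integral and interior.

At $p$, the element $g_p=\diag(a,d)$ is integral. By \eqref{levi}, the Siegel operator leaves the function $\varphi_{0,x}(Ba')$, where $a'$ is the lower right $r\times r$ block of $a$. This function is zero or comes from a translate of $\varphi_0$.

At $q$, the function $F$ is an eigenvector for the parahoric subgroup $J$ of type $(k+r,k)$, with a character ramified on the block of size $k$. The inducing representation is ramified on exactly one block, also of size $k$. So only one double coset in $P'\backslash G'/J$ can support $F$. At the long Weyl element of $G_k$, the section restricts to the one used for $\mathbf L$. This identifies the coset and the value on it.

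Thus the value at $g$ is $\zeta_r\cdots\zeta_{n-1}\mathbf L\varphi'_0(y)$, where $\varphi_0'$ is an $R$-linear combination of translates of $\varphi_0$ at $\Sigma p$. Modulo $\varpi^t$, it is a combination of $\OO$-valued vectors of $\pi$, and Proposition \ref{Lfunction} applies.
\end{proof}

\section{Nonvanishing Modulo $p$}\label{nonvanishing}

In this section, ``modulo $p$'' means modulo the maximal ideal of the coefficient ring.

\subsection{One CM Value}

Enlarge $\Sigma$ so that $\Sigma=\Sigma'\cup\{\ell_0\}$, with the following properties. The set $\Sigma'$ satisfies the previous assumptions, and the positive $\Sigma'$-units are dense in $\Z_p^\times$. The prime $\ell_0=u_0\bar u_0$ is split and not in $\Sigma'$, and $\mathbb F_{\ell_0}^\times$ has a character $\xi_0$ whose order is greater than $r$ and prime to $p$. Let $\Phi_{\ell_0}$ be $\xi_0\circ\det$ on $\GL_r(\Z_{\ell_0})$ and zero elsewhere, and let $g_{\ell_0}=\Upsilon_{u_0}$.

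\begin{lemma}\label{witness}
There are integral Schwartz functions $\Phi_\ell$ and elements $g_\ell\in G_r(\Q_\ell)$, for $\ell\in\Sigma'$, with the following property. The right translates of $f_{\Phi_\ell}$ by $g_\ell$, for $\ell\in\Sigma$, are interior, and for these sections and $Q=\emptyset$ we have $E_r[\varphi_1]\langle1,1\rangle\not\equiv0$ modulo $p$.
\end{lemma}

\begin{proof}
The section at $\ell_0$ is supported on the cosets of $\iota(1,H(\Z_{\ell_0}))$, so it is interior. The point $z_0$ is diagonal, and $\Upsilon_v$ and $\Upsilon_{u_0}$ lie in $\SL_2^r$ up to integral diagonal matrices. We absorb those matrices in the data. This multiplies $\Phi_{\ell_0}$ by a unit and replaces $\varphi_1$ by another function $\phi$ on $\GL_r(\Z_p)$ that is nonzero modulo $p$.

By strong approximation, we can find
\[
\beta=\ell_0^{-1}\gamma^*\diag(d,1,\dots,1)\gamma,\qquad\gamma\in\SL_r(\OO_\K),\quad d\text{ a positive $\Sigma'$-unit},
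\]
such that $\phi(\beta)$ is a unit. The Gauss sum $\hat\Phi_{\ell_0}(\beta)$ is also a unit. For $\ell\in\Sigma'$, let $\hat\Phi_\ell$ be the characteristic function of a small neighborhood of $\beta$. Let $E$ be the series $E_r[\phi]$ formed with the untranslated sections $f_{\Phi_\ell}$. By \eqref{fourier}, its coefficient at $\beta$ is a unit.

A lattice contains only finitely many positive matrices with the same diagonal as $\beta$. By shrinking the neighborhoods, we make the coefficients at all the others zero. The restriction of $E$ to $\SL_2^r$ is then nonzero modulo $p$. It is a function on a product of $r$ irreducible Igusa curves.

Now let $g_\ell=\left(\begin{smallmatrix}1&Y_\ell\\0&1\end{smallmatrix}\right)$, where $Y_\ell$ is diagonal with large entries in $\Q_\ell$. The translate of $f_{\Phi_\ell}$ is supported near the identity coset, so it is interior. As the $i$-th entries vary, the $i$-th coordinate of our CM point runs through elliptic curves whose endomorphism rings have unbounded conductor prime to $p$. These have infinitely many distinct ordinary reductions. A product of infinite sets is dense in a product of irreducible curves, so $E$ is nonzero at one of these points.
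\end{proof}

We fix these sections on $G_r$ for the rest of this section. The function $y\mapsto E_r[\varphi_1]\langle y,1\rangle$ is a nonzero automorphic form modulo $p$ on $H$. Fix a system of Hecke eigenvalues that occurs in it, and let $\rho_0$ be its residual Galois representation. The form transforms under $H(\Z_{\ell_0})$ by $\xi_0^{-1}\circ\det$, and the eigenvalues lift to a form in characteristic zero with the same property. Hence there is an element $\sigma_0\in I_{u_0}$, of pro-order prime to $p$, such that $\rho_0(\sigma_0)$ is a scalar of order greater than $r$.

\begin{definition}
A tame datum is \emph{admissible} if $1$ is not an eigenvalue of $(\rho_0\chi)(\Fr_w)$ for any $w\in Q$.
\end{definition}

By the local computation in Proposition \ref{Lfunction}, passing from $\emptyset$ to $Q$ applies to our form, modulo $p$, the Hecke polynomials that remove the Euler factors at $Q$. Therefore
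\begin{equation}\label{witnessQ}
\text{if $Q$ is admissible, then }E_r[\varphi_1]\langle y,1\rangle\not\equiv0\text{ for some $y$ in a fixed finite subset of }\mathbb H.
\end{equation}

\subsection{Theta Functions}

For an $\OO^\ur$-valued Schwartz function $\Xi$ on $M_{k\times r}(\K_\Sigma)$, let
\[
\Theta_\Xi(Z)=\sum_{u\in M_{k\times r}(\OO_\K[1/\Sigma])}\Xi(u)\,e^{2\pi\sqrt{-1}\tr(uZu^*)} .
\]
The Weil representation with splitting character $\mu^k$ extends this to an integral form of weight $k$ on $G_r(\A)$, spherical outside $\Sigma$. These forms are stable under $G_r(\Q_\Sigma)$. A product of two of them, of ranks $k$ and $k'$, is one of rank $k+k'$. Define $\Theta_\Xi\langle y,x\rangle$ using $\mu^k$ in place of $\chi_\xi$. It is a locally constant function of $x$ on the profinite set $Y=H(\Q)\backslash H(\A_f)/K^\Sigma$, where $K^\Sigma=\prod_{\ell\notin\Sigma}K_\ell$.

\begin{lemma}\label{theta}
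Let $y\in\mathbb H$, and let $Y_0\subset Y$ be open and closed. For all sufficiently divisible $k$, there is a $\Xi$ such that $x\mapsto\Theta_\Xi\langle y,x\rangle$ is the characteristic function of $Y_0$ modulo $p$.
\end{lemma}

\begin{proof}
We first claim that, for $k=1$, the functionals $\Xi\mapsto\Theta_\Xi\langle y,x\rangle$ modulo $p$ are nonzero, and that they are not proportional for distinct $x\in Y$.

Under $G_r\subset\mathrm{Sp}_{4r}$, the $\Theta_\Xi$ are the restrictions of the Riemann theta constants of genus $2r$ whose level $M$ is supported on $\Sigma$. When $8\mid M$, the theta constants of level $M$ define an immersion into projective space of the moduli scheme, over $\Z[1/M]$, of abelian varieties with a symmetric theta structure \cite[II, \S6]{Mu}. In particular, their base ideal on this smooth scheme is invertible. It is trivial in characteristic zero, and by $q$-expansions it vanishes on no component in characteristic $p$. So it is trivial above $p$, and the functionals are nonzero.

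Suppose the functionals at $x$ and $x'$ are proportional. By the immersion theorem, the two abelian varieties have reductions that are isomorphic, with their polarizations and their level structures at all $M$. Such an isomorphism commutes with $\K$, since it respects the level structures. Both varieties are prime-to-$p$ isogenous to products of elliptic curves with CM by $\OO_\K$. So they are canonical lifts, and the isomorphism lifts to characteristic zero. It is then given by an element of $G_r(\Q)$ fixing $z_0$, that is, by some $\iota(\gamma_1,\gamma_2)$. We get $\gamma_2x\in x'K^\Sigma$, which proves the claim.

By compactness, finitely many series of rank one define a map from $Y$ to a projective space over $\overline{\mathbb F}_p$ that has finite image and separates $Y_0$ from its complement. Choose a homogeneous polynomial that vanishes on the image of the complement and nowhere on the image of $Y_0$. Its values lie in a finite field, so suitable powers of it prove the lemma.
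\end{proof}

\subsection{A Fourier--Jacobi Coefficient}

\begin{proposition}\label{primitive}
There is an integer $k\geq1$ such that, if $\kappa>2(r+k)$ and $Q$ is any admissible tame datum, then the sections at $\Sigma$ can be chosen integral and interior with $\Eis\not\equiv0$ modulo $p$.
\end{proposition}

\begin{proof}
Let $Y_0$ be the image of $K$ in $Y$, where $K$ is small enough to fix the sections of Lemma \ref{witness}. Choose $k$ so that Lemma \ref{theta} holds for every $y$ in the finite set of \eqref{witnessQ}. We also take $k$ divisible by $p-1$ and by the order of $\mu$ modulo $p$. These choices depend only on data modulo $p$, so Remark \ref{kappa} allows us to assume $\kappa>2n$.

For $\ell\in\Sigma$, use the translate by $g_\ell$ of $f_{\Phi'_\ell}$, where
\[
\hat\Phi'_\ell\begin{pmatrix}b&u\\u^*&B\end{pmatrix}=1_{\Her_k(\Z_\ell)}(b)\,\Xi_\ell(u)\,\hat\Phi_\ell(B-u^*u).
\]
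For a general $\Xi$ we take a sum of such products. On the support of $\Phi'_\ell$, the lower right block $X_3$ of $X$ lies in the support of $\Phi_\ell$. The Lagrangian spanned by $(1,X)$ meets the space of $G_r$ inside the Lagrangian spanned by $(1,X_3)$. So these sections are interior. The section at $q$ has the same shape, with $\Xi_q$ spherical.

Let $m$ be a multiple of the class number of $\K$ such that $\varphi$ modulo $p$ is fixed by $K_p^m$. Apply $U^\flat_\alpha$ to $\Eis$, with $\alpha=(1,p^m,1)$. Then restrict to $G_k\times\{y\}$, with $y$ as in \eqref{witnessQ}, and take the Fourier coefficient at $b=1_k$. By (I1)--(I3), it suffices to show that the result is a unit.

We compute this coefficient on $G_n$. For $b=1_k$, put $B'=B-u^*u$, so that $\det\beta=\det B'$. For $\ell\notin S$, the Siegel series of $\beta$ vanishes unless $u$ is integral. In that case it equals the Siegel series of $B'$ for the character $\psi|\cdot|^{-k}$. Indeed, Siegel series interpolate densities of representations by unimodular lattices, and the unimodular block $1_k$ splits off. At $p$, formula \eqref{flat} imposes $u\equiv0\bmod\bar v^m$, and then $B\equiv B'\bmod p^m$.

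So \eqref{fourier} shows that, modulo $p$ and up to a unit, the coefficient of index $1_k$ is the form $\Theta'\cdot E'_r[\varphi_x]$ on $G_r$. Here $E_r'$ is attached to $\chi_\xi\mu^{-k}$, so it is congruent to $E_r$. The form $\Theta'$ is the translate by $(g_\ell)_{\ell\in\Sigma}$ of the part of $\Theta_\Xi$ with $u\equiv0\bmod\bar v^m$.

Let $\gamma_m$ generate $\bar v^m$, and take $\Xi(u)=\Xi'(\gamma_m^{-1}u)^{p^m}$. Since $\gamma_m\bar\gamma_m=p^m$, that part of $\Theta_\Xi$ has the same $q$-expansions modulo $p$ as $\Theta_{\Xi'}^{p^m}$. Choose $\Xi'$ so that the translate of $\Theta_{\Xi'}$ is the series of Lemma \ref{theta}. Then
\[
\sum_x\Theta'\langle y,x\rangle\,E'_r[\varphi_x]\langle y,x\rangle\equiv(\text{an index prime to }p)\cdot E_r[\varphi_1]\langle y,1\rangle,
\]
which is nonzero by \eqref{witnessQ}.
\end{proof}

From now on, $k$ is fixed as in this proposition, $\kappa>2n$, and all tame data are admissible.

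\section{Eisenstein Congruences}\label{congruences}

\subsection{The Eisenstein Ideal}

Let $Q\neq\emptyset$, put $\mathcal E=\mathcal E_r\cdots\mathcal E_{n-1}$, and let $\mathfrak a=(L_Q\mathcal E)+\m^t$. By \eqref{zetaeuler}, Proposition \ref{klingen} and Lemma \ref{lift}, $\Eis$ is congruent modulo $\mathfrak a$ to an $R$-form of some large weight $\kappa'$ that vanishes at all zero-dimensional cusps. Let $M'$ be the space of all forms of weight $\kappa'$ and level $K'$ with this vanishing property.

Take the $\OO$-algebra generated by $\mathcal H$ on $M'$, localize it at the residual eigenvalues of $\Eis$, and tensor it with $A$. Call the result $\T$. Its quotient by the relations $h=\lambda(h)$ and by the kernel of $A\to A_t$ has the form $A/I$. If an element $h\in\mathcal H\otimes A$ kills $M'\otimes A$, then $\lambda(h)\Eis\equiv0\bmod\mathfrak a$. So Proposition \ref{primitive} gives
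\begin{equation}\label{eisideal}
I\subset(L_Q\mathcal E)+\m^t\qquad\text{in }A^\ur .
\end{equation}

\subsection{Galois Representations of the Congruent Forms}

\begin{proposition}\label{galprop}
The algebra $\T$ is reduced. Each of its systems of eigenvalues has a Galois representation $\V$ of dimension $r+2k$, unramified outside $S$, and the following hold.
\begin{itemize}
\item[(G1)] The characteristic polynomials have coefficients in $\T$ and reduce in $A/I$ to those of $\V_\Eis$.
\item[(G2)] There is a $G_v$-stable filtration with graded pieces $\gr_1,\gr_2,\gr_3$, and a $G_{\bar v}$-stable filtration with graded pieces $\gr_3,\gr_1,\gr_2$. In each case the first piece is the subspace. The characters $\det\gr_i$ take values in $\T$ and reduce to $\det\V_i$, and $\dim\gr_i=\dim\V_i$. For $u=v,\bar v$, there is a character $\theta_u:G_u\to\T^\times$ reducing to $\chi\Psi$ such that $\gr_1\otimes\theta_u^{-1}$ is an unramified twist of a semistable representation with weights $0,\dots,1-k$.
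\item[(G3)] Let $\sigma$ generate the inertia at $w$ or $\bar w$, for $w\in Q$. Then $(d-1)(\sigma-1)(\sigma-d)=0$ for some $d\in\T$. For a suitable generator, $d$ reduces to $1+s_w$.
\item[(G4)] A $G_\K$-stable subspace that lies in the first step at $v$ and in the second step at $\bar v$ has dimension less than $k$. If it is a line, then $I_v$ acts on it by $\theta_v\eps^{-i}$ with $0<i<k$.
\end{itemize}
\end{proposition}

\begin{proof}
For large $\kappa'$, holomorphic forms are sums of Klingen Eisenstein series \cite{Ha}, \cite[\S27]{Sh00}. These are induced from a cuspidal representation $\sigma$ of weight $\kappa'$ on $G'_j$ and a character $\chi'^{-1}\circ\det$ of $\GL_{k-j}$, with $\chi'_\infty(z)=z^{\kappa'}$. In $M'$ only $1\leq j\leq k$ occurs. The induced representation $\Pi$ is irreducible at split primes, because $\sigma$ is unitary and $\kappa'$ is large. Put
\[
\V=\rho_\sigma^\vee\eps^{1-j}\oplus\bigoplus_{i=j}^{k-1}\bigl(\chi'\eps^{-i}\oplus\chi'^{-c}\eps^{r+1+i}\bigr).
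\]
Then (G1) follows from Chebotarev's theorem. With $0\leq i<k$, the Hodge--Tate weights fall into the groups
\[
\{\kappa'-i\},\ \{r+1+i\},\ \{1,\dots,r\}\ \text{ at }v,\qquad\{1,\dots,r\},\ \{-i\},\ \{r+1+i-\kappa'\}\ \text{ at }\bar v .
\]

The part of $\Pi_p^{K'_p}$ on which the $U_\alpha$ have unit eigenvalues embeds in the Jacquet module of type $(r,k,k)$. A constituent of that module that contributes divides the semisimplified Weil representation at $v$ into three parts. The unit condition says that the Newton number of each part equals the Hodge number of the corresponding group of weights. The Newton polygon lies above the Hodge polygon, and the weights are distinct. So the slopes of the three parts are separated, and they define a filtration by weakly admissible submodules. This is the filtration at $v$, and conjugate duality gives the one at $\bar v$.

The three cuspidal supports are therefore disjoint, and the geometric lemma shows that the $U_\alpha$ act by scalars on this part of $\Pi_p$. Hence $\T$ is reduced. The characters $\det\gr_i$ are given by the $U_\alpha$, up to inversion and fixed powers of $\eps$. By Proposition \ref{klingen}(i), they reduce to $\det\V_i$. Each $\GL_k$-factor of the constituent has a vector on which $\GL_k(\Z_p)$ acts through the determinant, so it is a twist of an unramified representation. Define $\theta_u$ by the diamond operators on $\Z_p^\times$ and by a lift of $\chi\Psi$ on $p$. This gives (G2).

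If the diamond character at $q$ is nontrivial, the Jacquet module of type $(k+r,k)$ shows that $\Pi_q$ is irreducibly induced from an unramified representation and a twist of one by that character. Then inertia acts semisimply, with the stated eigenvalues. If the character is trivial, then $d=1$. This gives (G3).

For (G4), consider a constituent of $\rho_\sigma^\vee\eps^{1-j}$ whose weights at $v$ all lie in the first group. It is pure, of weight bounded independently of $\kappa'$. So its weights at $\bar v$ all lie in the last group, and it does not lie in the second step at $\bar v$. A subspace as in (G4) is therefore a sum of characters $\chi'\eps^{-i}$ with $i\geq j\geq1$.
\end{proof}

\section{Patched Families and Selmer Groups}\label{patching}

\subsection{Families}

Fix a nonprincipal ultrafilter on the positive integers $N$. Limits, and the words ``most $N$'', refer to it. Consider a sequence $\cQ=(Q_N,t_N)$ of tame data, with the $Q_N$ numbered and of the same size, and with $t_N\to\infty$. We regard $\cQ$ as a finite set of \emph{ultraprimes} $w=(w_N)$. The ring $A=\Lambda[[s_w:w\in\cQ]]$ does not depend on $N$.

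Let $\OO^*$ be the $\varpi$-adic completion of the ultrapower of $\OO^\ur$. It is a complete discrete valuation ring with uniformizer $\varpi$. Let $A^*$ be the power series ring over $\OO^*$ in the same variables as $A$. It is faithfully flat over $A^\ur$. The elements $L_{Q_N}$ have a limit $L\in A^*$. For each $e$, the ideal $I_N+\m^e\subset A$ is the same for most $N$, and we let $I_\infty$ be the intersection of these ideals. By \eqref{eisideal},
\begin{equation}\label{patchedideal}
I_\infty\subset L\,\mathcal E\,A^* .
\end{equation}

Choose ideals $\mathfrak a_i$ whose classes, of orders $n_i$, form a basis of the $p$-class group of $\K$. Let $\K'/\Q$ be a finite Galois extension, unramified outside $\Sigma'p$, that trivializes $T/\varpi$ and $\chi$ modulo $\varpi$. We also require it to contain $\K(\mu_p)$ and an $n_i$-th root of a generator of each $\mathfrak a_i^{n_i}$. By class field theory, $\eta_w$ exists for almost all $w$ that split completely in $\K'(\mu_{p^t})$.

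Let $\G_N$ be the Galois group over $\Q$ of the maximal pro-$p$ extension of $\K'$ unramified outside $S_N$. These groups have a bounded number of generators. Let $\G$ be the completion of $\prod_N\G_N$ with respect to the limits of continuous homomorphisms from the $\G_N$ to a fixed finite group. It is a finitely generated profinite group, with a subgroup $\G_\K$ of index two. Each $w\in\cQ$ gives commuting elements $\Fr_w$ and $\sigma_w$ of $\G_\K$. Here $\sigma_w$ generates the inertia, and $\Psi(\sigma_w)=1+s_w$.

For a finite module, $H^1$ of $\G$ equals $H^1$ of $\G_N$ for most $N$, and all the groups in the Poitou--Tate sequence have bounded order. So local duality, the reciprocity law and the Greenberg--Wiles formula pass to the limit. They then hold for representations over local fields as well; compare \cite[\S2]{Sw}.

\begin{lemma}\label{cheb}
Let $g\in\G$ fix $\K'$ and satisfy $\eps(g)=1$. Then we can add to $\cQ$ an ultraprime whose Frobenius maps to $g$.
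\end{lemma}

\begin{proof}
Represent $g$ by elements $g_N\in G_{\K'}$, and decrease the $t_N$ so that $g_N$ fixes $\mu_{p^{t_N}}$. The element $\sigma_0$ is trivial in $\G_N$. For some $i$, the matrix $(\rho_0\chi)(g_N\sigma_0^i)$ does not have the eigenvalue $1$. Apply Chebotarev's theorem to $g_N\sigma_0^i$ in larger and larger finite quotients.
\end{proof}

\begin{definition}
An ultraprime $w$ is of the \emph{first kind} if $\Fr_w$ is nontrivial in $\Gamma$. A \emph{family} is obtained from $\emptyset$ by adding ultraprimes one at a time. Each new $w$ must be of the first kind or satisfy $\eta_{w'}(\Fr_w)\neq0$ for two earlier $w'$ of the first kind. A family is \emph{generic} if the reciprocity map
\[
\prod_{u\mid\Sigma p}(\K_u^\times\widehat\otimes\,\Z_p)/\text{torsion}\longrightarrow\Gamma\times\Z_p^\cQ
\]
is injective.
\end{definition}

Generic families exist. Indeed, up to finite groups, the kernel of the map to $\Gamma$ comes from the $\Sigma p$-units. On these, $\eta_w$ is the Kummer character evaluated at $\Fr_w$. The group $G_{\K'(\mu_{p^\infty})}$ detects all these Kummer characters, and it is generated by elements that are nontrivial in $\Gamma$. So finitely many ultraprimes of the first kind suffice. A generic family has at least two elements, and it stays generic when enlarged.

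By \eqref{interp}, setting $s_w=0$ takes $L$ to $P_w$ times the element attached to $\cQ\smallsetminus\{w\}$. Also $L_\emptyset\neq0$, since the Euler product converges. In a family, this gives
\begin{equation}\label{sw}
s_w\nmid L\quad\text{and}\quad P_w\neq0\text{ in }A/(s_w),\qquad\text{for all }w\in\cQ .
\end{equation}
To see this, set $s_w$ and all variables not of the first kind equal to zero. Each Euler factor that appears is then a nonzero polynomial in a nontrivial group element.

In a generic family, the $\Psi(\Fr_u)$ with $u\mid\Sigma$ are independent variables. By temperedness, $P_u$ and $P_u^*$ have no common root. So Lemma \ref{euler} gives
\begin{equation}\label{PSigma}
P_\Sigma\mid L\qquad\text{in }A^*[1/p].
\end{equation}

\subsection{Selmer Modules}

We consider two types of Selmer problem $W$. In both, $W_0$ is a fixed representation over $\OO$ or $\OO/\varpi$, unramified outside $\Sigma p$.
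\begin{itemize}
\item \emph{Type $\K$}: $W=W_0\otimes A(\Psi^{-1})$, as a representation of $\G_\K$.
\item \emph{Type $\Q$}: $W=W_0\otimes A(\Psi_+^{-1})$, as a representation of $\G$. Here $W_0$ is a character, and $\Psi_+$ is the composite of $\Psi$ with the transfer.
\end{itemize}
For an $A$-module $M$, consider the cocycles with values in $W\otimes_AM$ that vanish on $G_v$. For type $\K$, we also require them to be unramified at the conjugates $\bar w$ of the ultraprimes. This functor of $M$ is represented by a finitely generated $A$-module $\X_W$. Let $Z_W$ generate its characteristic ideal, with $Z_W=0$ if the module is not torsion.

After inverting $p$, let $\X^\ur_W$ be the quotient that represents the classes unramified at $\Sigma$, and define $Z_W^\ur$ accordingly. The kernel of $\X_W\to\X_W^\ur$ is a quotient of the sum, over the places $u$ above $\Sigma$, of the Frobenius coinvariants of $W^\vee(1)^{I_u}$. Hence
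\begin{equation}\label{ur}
Z_W\ \text{ divides }\ Z_W^\ur\prod_{u\mid\Sigma}\det\bigl(1-\Fr_u\mid W^\vee(1)^{I_u}\bigr)\quad\text{in }A[1/p].
\end{equation}

\begin{lemma}\label{square}
For type $\K$ and $W_0=T$, the module $\X_W$ is presented by a square matrix. Let $F\in A$ be its determinant. Up to units, setting $s_w=0$ takes $F$ to $P_w$ times the element attached to $\cQ\smallsetminus\{w\}$, and adding $\ell$ to $\Sigma$ multiplies $F$ by $\prod_{u\mid\ell}P_u$. For $\cQ=\emptyset$, the element $F$ generates the characteristic ideal of $X^\Sigma$, which is understood to be zero if $X^\Sigma$ is not torsion.
\end{lemma}

\begin{proof}
At level $N$, our functor is $H^1(C\otimes M)$, where
\[
C=\mathrm{Cone}\bigl(R\Gamma(G_{\K,\Sigma p\cup Q_N},W)\to R\Gamma(\K_v,W)\bigr)[-1].
\]
This complex is perfect and has Euler characteristic zero. Modulo $\m$, its $H^0$ is clearly zero. Its $H^3$ vanishes by Poitou--Tate duality, because no condition is imposed at $\bar v$. So $C$ is given by a square matrix in degrees $1$ and $2$, of bounded size.

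Allowing ramification at a place $u$ where $W$ is unramified extends $C$ by the complex $1-\Fr_u:W(-1)\to W(-1)$. The determinant of this complex is $P_u$ up to a unit. We now pass to the limit of the matrices. Finally, for $\cQ=\emptyset$, the modules $\X_W$ and $X^\Sigma$ differ by a subquotient of the dual of $H^0(\K_v,W\otimes\Lambda^\vee)$. This is finitely generated over $\OO$, hence pseudo-null.
\end{proof}

Suppose that $\cQ'$ is an enlargement of the family $\cQ$. At each step, $F$ and $L$ acquire the same nonzero Euler factor. With the units in $F$ chosen compatibly, it follows that
\begin{equation}\label{descent}
\text{if }b'F'=a'L'\text{ for }\cQ',\text{ then }bF=aL\text{ for }\cQ,
\end{equation}
where $a$ and $b$ are obtained from $a'$ and $b'$ by setting the new variables equal to zero.

From now on $\psi$ and $\nu_j$ refer to $\xi=1$. For $r\leq j<n$, let $W_j^-$ and $W_j^+$ be the problems of type $\Q$ given by the odd character $\nu_j^{-1}\eps$ and the even character $\nu_j^{-1}\eps\chi_\K$. Write $Z_j^\pm$ for their characteristic elements.

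The \emph{residual problems} are the following, for all $i$ modulo $p-1$. Those of type $\K$ are given by the Jordan--H\"older factors of $(T/\varpi)(i)$. Those of type $\Q$ are given by the reductions of $\psi^{-1}\eps^i$ and $\psi^{-1}\eps^i\chi_\K$. We call a generic family \emph{primitive} if $\X_W$ is torsion over $A/\varpi$ for every residual problem. In that case $F$ and the $Z_j^\pm$ are nonzero modulo $\varpi$.

\subsection{The Lattice Construction}

\begin{proposition}\label{lattice}
Let $\cQ$ be a generic family.
\begin{itemize}
\item[(i)] $L$ divides $F\prod_{j=r}^{n-1}Z_j^+Z_j^{-,\ur}$ in $A^*[1/p]$.
\item[(ii)] If $\cQ$ is primitive, then $\varpi\nmid L$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\p\supset I_\infty$ be a height one prime of $A$ that contains no $s_w$. We will show that $\p\neq(\varpi)$ if $\cQ$ is primitive, and that
\begin{equation}\label{goal}
\ord_\p I_\infty\leq\ord_\p\Bigl(F\prod_jZ_j^+Z_j^-\Bigr)\qquad\text{if }\p\neq(\varpi).
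\end{equation}
This suffices. By \eqref{patchedideal} and flatness, $L\mathcal E$ divides the greatest common divisor of $I_\infty$. By \eqref{ur}, $Z_j^-$ divides $\mathcal E_jZ_j^{-,\ur}$. By \eqref{sw}, the primes $(s_w)$ can be ignored.

\emph{Step 1: patching.} Let $\R_N$ be the $\T_N$-algebra generated by $G_\K$ acting on the product of the representations $\V$. It has a bounded number of algebra generators, and all words in them are integral of degree $r+2k$. By Shirshov's height theorem, it has a bounded number of generators as a $\T_N$-module.

Let $\T^h$ be the henselization of the ultraproduct of the $\T_N$ at the inverse image of $\p$ under its surjection onto $A/I_\infty$. Let $\R$ be the base change to $\T^h$ of the ultraproduct of the $\R_N$. It is a finite $\T^h$-algebra. Because the number of module generators is bounded, reduction modulo $I_\infty+\m^e$ commutes with the ultraproduct. So the Galois action on the reduction of $\R$ modulo the Eisenstein ideal factors continuously through $\G_\K$.

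The rings $\T_N$ are reduced and henselization is flat. So an element of $\T^h$ or $\R$ is zero if it vanishes at every \emph{point}. By a point we mean a homomorphism from $\T^h$ to an algebraically closed field that extends an ultraproduct of systems of eigenvalues. At each point we have a representation $\V$ satisfying (G1)--(G4). For (G4), note that stability of a subspace can be tested on a bounded number of generators.

\emph{Step 2: idempotents.} Let $u=v$ or $\bar v$. For $(i,j)\neq(0,0)$, genericity shows that $\Psi^i(\Psi^c)^j$ has image of rank two on $G_u$. Since $\p$ has height one, the elements of $G_u^{\rm ab}\widehat\otimes\Z_p\simeq\Z_p^2$ on which this character is algebraic over the constants modulo $\p$ lie on a line. Choose $g\in G_u$ outside these lines for all $|i|,|j|\leq k$, with $\eps(g)$ of infinite order.

Modulo $\p$, the eigenvalues of $g$ on $\V_1,\V_2,\V_3$ are then disjoint. Moreover, each of these three sets is the only set of eigenvalues of its size with its product. By Hensel's lemma, we get idempotents $e_1,e_2,e_3\in\T^h[g]$ for $u=v$, and $\bar e_1,\bar e_2,\bar e_3$ for $u=\bar v$. The determinants in (G2) show that at every point the filtrations are
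\[
e_1\V\subset(e_1+e_2)\V\quad\text{at }v,\qquad\bar e_3\V\subset(\bar e_3+\bar e_1)\V\quad\text{at }\bar v .
\]
Hence the same formulas define $G_u$-stable filtrations on every $\R$-module.

Consider an extension of $\R$-modules whose quotient is a constituent of $\V_1$. If the submodule is a constituent of $\V_2$ or $\V_3$, then $e_1$ splits the extension at $v$. If it is a constituent of $\V_2$, then $\bar e_1$ also splits it at $\bar v$. Finally, $d-1$ is a unit in (G3), so the inertia at $w$ and $\bar w$ acts semisimply.

Thus an extension by a constituent of $\V_3$ gives a class for a problem of type $\K$. An extension by a constituent of $\V_2$ gives a class over $\K$ that is trivial at $v$ and $\bar v$. Its two eigencomponents under $c$ are classes for problems of type $\Q$.

\emph{Step 3: the prime $(\varpi)$.} Suppose that $\p=(\varpi)$ and that $\cQ$ is primitive. The algebra $\R$ is Cayley--Hamilton, so its simple modules are the Jordan--H\"older factors of $\V_\Eis$ modulo $\p$ \cite[\S2]{Ch}. By Step 2 and primitivity, every extension of a factor of $\V_1$ by a factor of $\V_2\oplus\V_3$ splits. So the reduction of the projective module $\R e_1$ has all its factors in $\V_1$. By Nakayama's lemma, $(1-e_1)\R e_1=0$ and $\bar e_2\R e_1=0$. At any point, $e_1\V$ is then a stable subspace of dimension $k$ that contradicts (G4). This proves (ii).

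From now on $\p\neq(\varpi)$. We refine $e_1$ to the idempotent $e$ of rank one that belongs to the eigenvalue $\chi\Psi(g)$.

\emph{Step 4: modulo $\p$, every $\R$-module extension of $\chi\Psi$ by $\chi\Psi\eps^{-i}$, with $0<i<k$, splits.} Let $\mathfrak J\subset\Z_p[[G_{\Q_p}]]$ be the common annihilator of the semistable representations with weights in $[1-k,0]$. If $\mathfrak J$ kills a lattice, then by compactness each finite quotient of the lattice is a quotient of a lattice in such a representation. By Liu's theorem \cite{Liu}, the lattice is then semistable. The nonsplit extension of $\Q_p$ by $\Q_p(-i)$, which is unique up to scalars, is not de Rham. So $\mathfrak J$ does not kill it.

On the other hand, (G2) shows that the twist of $\mathfrak J$ by $\theta_u^{-1}$ kills $\gr_1$ at every point. So it kills our extension. The class of the extension is therefore trivial at $v$ and $\bar v$. By Step 2 it is unramified at the ultraprimes, and $H^1(\K_u,\Q_p(-i))=0$ for $u\mid\Sigma$. So it is an everywhere locally trivial class of $G_{\K,\Sigma p}$. The group of such classes is dual to a subgroup of $H^2(G_{\K,\Sigma p},\Q_p(i+1))$, which vanishes by Soul\'e's theorem \cite{So}.

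\emph{Step 5: at no point is $e\V$ stable.} Otherwise $G_\K$ would act on this line by the character $g\mapsto\tr(eg)\in\T^h$, which reduces to $\chi\Psi$. The line would then lie in $e_1\V\cap\bar e_1\V$. By (G4), this character would equal $\theta_v\eps^{-i}$ on $I_v$ for some $i>0$. But if $\eps(g)$ has infinite order, the difference of the two values at $g$ is a unit of $\T^h$.

\emph{Step 6: lengths.} Let $m\leq\ord_\p I_\infty$ and $B=A_\p/\p^m$, a quotient of $\T^h$. Let $\tau_0=\chi\Psi,\tau_1,\tau_2,\dots$ be the constituents of $\V_\Eis\otimes B$. They are residually distinct and absolutely irreducible, so the group algebra surjects onto $\prod\mathrm{End}(\tau_j)$. The trace form of this product is nondegenerate, so by (G1) the surjection factors through $\R$.

Put $\R'=(1-e)\R(1-e)$ and $\mathcal N=(1-e)\R e$. We have $e\R e=\T^he$, and $e\R\mathcal N$ maps to zero in $B$. So there is an exact sequence of $\R$-modules
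\[
0\to\mathcal N\otimes B\to\R e\otimes B\to\tau_0\to0 .
\]
For $j\neq0$, pushing out this sequence embeds $\Hom_{\R'}(\mathcal N,\tau_j)$ in $\mathrm{Ext}^1(\tau_0,\tau_j)$. Indeed, a splitting must send the generator of $\tau_0$ to the image of $e$. Let $m_j$ be the length of this $\Hom$ module. By Steps 2 and 4, $\sum m_j$ is at most the right side of \eqref{goal}.

Choose generators $x_1,\dots,x_s$ of $\mathcal N$ over $\R'$. The rows of the images under $\tau_j$ of their relations span a submodule of $B^{s\dim\tau_j}$ of colength $m_j$. This submodule is generated by $s\dim\tau_j$ elements. Since $\R'$ surjects onto $\prod_{j\neq0}\mathrm{End}(\tau_j)$, there is a single matrix of relations $D\in M_s(\R')$ such that $\det\tau_j(D)$ generates $\p^{m_j}B$ for every $j$.

The determinant of $D$ on $((1-e)\V)^s$ is a polynomial in traces. So it lies in $\T^h$ and reduces to $\prod_j\det\tau_j(D)$. At each point, $D$ kills $(x_1y,\dots,x_sy)$, where $y$ spans $e\V$. This vector is nonzero by Step 5, so the determinant is zero. Hence $\sum m_j\geq m$, which proves \eqref{goal}.
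\end{proof}

\subsection{Auxiliary Primes}

Let $\cQ$ be generic, and let $z$ be a continuous homomorphism from $A$ to the integers of a local field $k_z$, of either characteristic. Write $W_z$ for the specialization of a problem $W$. In characteristic zero, a problem may carry the unramified condition at $\Sigma$, and $\X_W$ then stands for $\X_W^\ur$. Suppose that $W_z$ is irreducible. We say that $z$ is \emph{good} for $W$ if the following hold.
\begin{itemize}
\item[(Z1)] $z(1+s_{w_1})$ has infinite order for some $w_1\in\cQ$.
\item[(Z2)] $H^0(\K_v,W_z)=0$.
\item[(Z3)] The local groups $H^2$ of $W_z$, at the places where no condition is imposed, are all zero. If $W$ is even of type $\Q$, their dimensions may instead add up to $1$.
\end{itemize}

\begin{proposition}\label{aux}
Suppose that $z$ is good for each problem in a finite set. Then $\cQ$ has an enlargement $\cQ'$, with ring $A'$ and $\mathfrak I=\ker(A'\to A)$, with the following property. Let $\m_z$ be the maximal ideal of the localization $A'_z$. For each problem $W$ in the set, there are an integer $h\geq0$ and an element
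\[
\widetilde Z\in\mathrm{Fitt}(\X'_W)_z\quad\text{with}\quad\widetilde Z\in\mathfrak I^h,\qquad\widetilde Z\notin\m_z^{h+1}.
\]
For residual problems, $A'$ is replaced here by $A'/\varpi$. If all the problems are of type $\Q$, the new ultraprimes can be taken of the first kind.
\end{proposition}

\begin{proof}
Let $\gamma$ be a product of inertia elements at $v$ and $\bar v$ corresponding to $(x,x^{-1})\in\Z_p^\times\times\Z_p^\times$, with $x$ of infinite order. Replace it by a power so that it fixes $\K'$. Then $\gamma$ is nontrivial in $\Gamma$. It is trivial under $\eps$, under all $\eta_w$, and on the problems of type $\Q$.

The element $\sigma_{w_1}$ acts on each $W_z$ by a scalar $a$ of infinite order. Choose $i$ so that $\sigma_{w_1}^i\gamma$ has no eigenvalue $1$ on any $W_z$. Add two ultraprimes $w_0,w_0'$ with this Frobenius. They are of the first kind, and $z$ remains good.

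Put $g_0=\sigma_{w_0}\sigma_{w'_0}$, and multiply it by $\gamma$ if all the problems are of type $\Q$. Let $\G_0$ be the normal subgroup of elements that fix $\K'$ and are trivial under $\eps$, the $W_0$, and the present characters $\Psi$ and $\Psi^c$. All further ultraprimes $w$ will have Frobenius in $g_0\G_0$. They are then allowed in a family, and $\Fr_w$ and $\sigma_w$ act trivially on $W$ modulo $\mathfrak I$.

At such a $w$, we impose on $H^1$ of $W_z$ a condition
\[
c(\sigma_w)=x_w\,c(\Fr_w),\qquad x_w\in k_z .
\]
Let $\Sel_x$ be the resulting Selmer group, and let $\Sel_x^*$ be the dual Selmer group of $W_z^\vee(1)$. Each new condition has dimension $\dim W_z$. So (Z1), (Z3) and the Greenberg--Wiles formula give $\dim\Sel_x\leq\dim\Sel^*_x$.

We claim that, after adding enough ultraprimes, each $W$ has $\Sel_x=0$ for some $x$. Suppose that $c\in\Sel_x$ is nonzero, and choose a nonzero $c^*\in\Sel_x^*$. The element $\sigma_{w_1}$ is central in $\G_\K/\G_0$, and it acts on the two representations by $a$ and $a^{-1}$. So $c$ and $c^*$ restrict to nonzero homomorphisms on $\G_0$, and their images span by irreducibility.

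If $\langle c(g),c^*(g)\rangle$ vanished on $\G_0$, we would have
\[
\langle c(g),c^*(g')\rangle+\langle c(g'),c^*(g)\rangle=0\qquad\text{for all }g,g'\in\G_0 .
\]
Conjugating $g$ by $\sigma_{w_1}$ would then give $(a-a^{-1})\langle c(g),c^*(g')\rangle=0$, a contradiction. So for some $g\in\G_0$, the function $j\mapsto\langle c(g_0g^j),c^*(g_0g^j)\rangle$ is a polynomial of degree two. As $p$ is odd, it is nonzero for some $j\in\{0,1,2\}$. Add an ultraprime $w$ with Frobenius $g_0g^j$.

On the Selmer group with no condition at $w$, let $\mathsf s$ and $\mathsf f$ denote evaluation at $\sigma_w$ and at $\Fr_w$. The kernel of $\mathsf s$ is the old Selmer group. By the reciprocity law, the image of $\mathsf s$ is orthogonal to $c^*(\Fr_w)$. So $\mathsf f(c)$ is not in that image, and $\mathsf s-x_w\mathsf f$ has larger rank than $\mathsf s$ for general $x_w$. Thus the Selmer group of $W$ becomes smaller. For general $x_w$, those of the other problems do not grow. The claim follows by induction.

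Let $\cQ'$ be the resulting family, and fix $W$. Consider homomorphisms $\tau=\eta_{w_0}+\sum\tau_w\eta_w$ with values in $k_z$, where $w$ runs over the ultraprimes added in the claim. For type $\Q$, we compose $\tau$ with the transfer. Put $x_w=\tau(\sigma_w)/\tau(\Fr_w)$. The map $(\tau_w)\mapsto(x_w)$ has the identity as its derivative at $0$. The vanishing of $\Sel_x$ is a Zariski open condition. So we can choose $\tau$ with $\Sel_x=0$.

Choose a minimal set of $h$ generators of $(\X'_W)_z$. Since $\Fr_w$ and $\sigma_w$ commute, the universal cocycle satisfies
\[
(\Fr_w-1)\,c(\sigma_w)=(\sigma_w-1)\,c(\Fr_w).
\]
These are relations among the generators, with coefficients in $\mathfrak I$. The homomorphism $\tau$ defines a derivation $A'_z\to k_z$. It turns the matrix of these relations, up to sign, into the map
\[
c\longmapsto\bigl(\tau(\Fr_w)c(\sigma_w)-\tau(\sigma_w)c(\Fr_w)\bigr)_w
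\]
on $\Hom(\X'_W,k_z)$. By (Z2), the kernel of this map is $\Sel_x=0$. So some $h\times h$ minor $\widetilde Z$ of the matrix has nonzero image in $\m_z^h/\m_z^{h+1}$.
\end{proof}

\begin{corollary}\label{trivialzero}
In Proposition \ref{aux}, suppose that $z$ takes values in $\OO$. Let $b\in A'^*[1/p]$ divide a product of the characteristic elements of the modules $\X'_W$. If $b$ has nonzero image in $A^*[1/p]$, then $z(b)\neq0$.
\end{corollary}

\begin{proof}
In the localization at $z$, the element $b$ divides a product $\widetilde Z\in\mathfrak I^h\smallsetminus\m_z^{h+1}$. The ideal $\mathfrak I$ is generated by variables and does not contain $b$. So $\widetilde Z/b\in\mathfrak I^h\subset\m_z^h$, and therefore $b\notin\m_z$.
\end{proof}

\section{Proof of the Main Theorem}\label{proof}

\subsection{Choice of Points}

\begin{lemma}\label{existprim}
Every generic family has a primitive enlargement.
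\end{lemma}

\begin{proof}
Each local group at which (Z2) or (Z3) is tested contains an element with nontrivial image under $\Psi$, or under $\Psi_+$ for type $\Q$. Choose $z:A\to(\OO/\varpi)[[Y]]$ that is nontrivial on these finitely many group elements. Their values are then transcendental over $\OO/\varpi$, so $z$ is good for all residual problems. Proposition \ref{aux} gives an enlargement in which all their Fitting ideals are nonzero.
\end{proof}

\begin{lemma}\label{goodpoint}
Let $\cQ$ be generic, and let $\mathfrak q\neq(\varpi)$ be a height one prime of $A^*$ with $\mathfrak q\cap A\neq0$. After enlarging $\OO$, there is an $\OO$-valued point $z$ on $\mathfrak q$ that is good for the irreducible constituents of $T[1/p]$, with the unramified condition at $\Sigma$. If $\mathfrak q$ contains no $s_w$, we may also take $z$ good for the $W_j^+$, and for the $W_j^-$ with the unramified condition at $\Sigma$.
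\end{lemma}

\begin{proof}
Each failure of goodness confines $z$ to one of countably many closed subsets of $\mathrm{Spec}\,A[1/p]$. We check that none of them contains $\mathfrak q\cap A$.

For (Z1), these subsets have codimension at least two, since $|\cQ|\geq2$. The same holds for the conditions at $v$ and $\bar v$, by genericity. For type $\K$, a nonzero $H^2$ at $w$ requires $s_w=P_w=0$, which has codimension two by \eqref{sw}. For type $\Q$, it requires $s_w=0$, and this divisor is excluded by hypothesis. For $W_j^+$, a nonzero $H^2$ at two primes of $\Sigma$ has codimension two, again by genericity.

After a change of variables, $\mathfrak q\cap A$ and $\mathfrak q$ are generated by distinguished polynomials in the last variable, and the second divides the first. Choose the other coordinates in $\varpi\OO$, outside countably many hypersurfaces. Every point of $\mathfrak q$ above them is algebraic over $\Q_p$ and has the required properties.
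\end{proof}

\subsection{The Lower Bound}

\begin{proposition}\label{lower}
For every generic family, $L$ divides $F$ in $A^*[1/p]$.
\end{proposition}

\begin{proof}
By \eqref{descent} and Lemma \ref{existprim}, we may assume that the family is primitive. Suppose that the denominator of $F/L$ has a prime factor $\mathfrak q\neq(\varpi)$. It contains no $s_w$, by \eqref{sw}. By Proposition \ref{lattice}(i), it contains a nonzero element of $A$. Choose $z$ on $\mathfrak q$ by Lemma \ref{goodpoint}.

Apply Proposition \ref{aux} to the problems $W_j^+$ and the unramified problems $W_j^-$, using ultraprimes of the first kind. Then $L'$ has nonzero image in $A^*$. Write $F'/L'=a'/b'$ in lowest terms. The element $b'$ divides $L'$, so its image in $A^*[1/p]$ is nonzero. By Proposition \ref{lattice}(i) for $\cQ'$, it also divides the product of the characteristic elements of these problems. So $z(b')\neq0$ by Corollary \ref{trivialzero}. By \eqref{descent}, $F/L$ is then regular at $z$, a contradiction.
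\end{proof}

\subsection{The Equality}

\begin{proof}[Proof of Theorem \ref{main}]
Take a primitive family. Then $\varpi\nmid F$, and $\varpi\nmid L$ by Proposition \ref{lattice}(ii). So Proposition \ref{lower} shows that $u=F/L$ lies in $A^*$ and is not divisible by $\varpi$.

Suppose that $u$ is not a unit. Choose a point $z$ on one of its prime factors by Lemma \ref{goodpoint}. Apply Proposition \ref{aux} to the irreducible constituents of $T[1/p]$, with the unramified condition at $\Sigma$. By Proposition \ref{lower} for the enlarged family, $u'=F'/L'$ lies in $A'^*[1/p]$. By \eqref{descent}, its image in $A^*[1/p]$ is $u\neq0$.

By \eqref{ur}, $F'$ divides $P_\Sigma$ times the product of the characteristic elements of these problems. By \eqref{PSigma}, $P_\Sigma$ divides $L'$. So $u'$ divides that product. Corollary \ref{trivialzero} gives $z(u)=z(u')\neq0$, a contradiction. Hence $u$ is a unit.

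Now apply \eqref{descent} down to the empty family. It shows that $F_\emptyset$ and $L_\emptyset$ generate the same ideal of $\OO^*[[\Gamma]]$. By faithful flatness, they generate the same ideal of $\Lambda^\ur$. As $L_\emptyset\neq0$, Lemma \ref{square} and Proposition \ref{Lfunction} give the theorem, with $\mathcal L^\Sigma=L_\emptyset$. For the original set $\Sigma$, we divide both sides by the added Euler factors.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $Z^1_v(M)$ be the group of cocycles with values in $M$ that vanish on $G_v$. By Lemma \ref{square}, it is dual to the cokernel of a square matrix over $\OO$ with determinant $\xi(F_\emptyset)$. The corollary follows from the exact sequence
\[
0\to H^0(\K,M)\to H^0(\K_v,M)\to Z^1_v(M)\to\Sel^\Sigma(M)\to0 .\qedhere
\]
\end{proof}

\end{document}
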